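\documentclass[11pt,reqno]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{conjecture}[thm]{Conjecture}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\diam}{\mathrm{diam}}
\newcommand{\fix}{\mathsf{fix}}
\newcommand{\emb}{\mathsf{emb}}
\newcommand{\vv}{\mathfrak{v}}
\newcommand{\ee}{\mathfrak{e}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
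\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\lnew}{\lambda_1^{\mathrm{new}}}

\title{Random covers of a closed hyperbolic surface\\
have no new eigenvalues below $\frac14-n^{-1/3+\varepsilon}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix a closed connected orientable hyperbolic surface and choose one of its
degree-$n$ covers uniformly at random. We prove that for every
$\varepsilon>0$, with probability $1-O(1/n)$, the Laplacian of the cover has no
new eigenvalue below $\frac14-n^{-1/3+\varepsilon}$. The best previous bound was
$\frac14-cn^{-b}$, with an unspecified $b>0$ depending on the genus. For all but
finitely many $\lambda\in(0,\frac14)$ we also determine, up to constant factors,
the probability of a new eigenvalue below $\lambda$.
\end{abstract}

\tableofcontents

\section{Introduction}

A $d$-regular graph is a good expander when its second adjacency eigenvalue lies
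far below $d$. As the number $n$ of vertices grows, this eigenvalue cannot stay
below $2\sqrt{d-1}$, the spectral radius of the $d$-regular tree, by any fixed
amount \cite{Nil}. Friedman \cite{Fri} showed that random regular graphs attain
this bound asymptotically, and Huang, McKenzie and Yau \cite{HMY} showed that
the discrepancy is of order $n^{-2/3}$. This paper is about the size of the
corresponding discrepancy for random covers of a surface.

Let $X=\Gamma\backslash\HH$ be a closed connected orientable hyperbolic surface
of genus $g\ge2$, and write
\[
\Gamma=\langle a_1,\dots,a_{2g}\mid R\rangle,\qquad
R=[a_1,a_2]\cdots[a_{2g-1},a_{2g}].
\]
Each $\phi\in\Hom(\Gamma,S_n)$ is the monodromy of a degree-$n$ cover $X_\phi$
with a fiber labeled by $[n]=\{1,\dots,n\}$. We choose $\phi$ uniformly, and
write $\Pb_n$ and $\E_n$ for probability and expectation. The \emph{new}
eigenvalues of $X_\phi$ are those of the Laplacian on the orthogonal complement
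of the functions lifted from $X$. The smallest is denoted $\lnew$. The role of
$2\sqrt{d-1}$ is played by $\frac14$, the bottom of the spectrum of $\HH$
\cite{Hub}.

The following bounds are known to hold with probability tending to one. Magee,
Naud and Puder \cite{MNP} proved $\lnew\ge\frac3{16}-\varepsilon$. Magee, Puder
and van Handel \cite{MPvH} replaced $\frac3{16}$ by $\frac14$. Hide, Macera and
Thomas \cite{HMT1} deduced from that work that $\lnew\ge\frac14-cn^{-b}$, for an
unspecified $b=b(g)>0$. The analogy with graphs predicts more
\cite[\S1.1]{HMT1}.

\begin{conjecture}\label{conj}
For every $\varepsilon>0$, $\lnew\ge\frac14-n^{-2/3+\varepsilon}$ with
probability tending to one.
\end{conjecture}

Our main theorem gives half of the conjectured exponent, for every base surface.

\begin{thm}\label{thm:main}
Let $X$ be a closed connected orientable hyperbolic surface. For every
$\varepsilon>0$,
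\[
\Pb_n\Big[\lnew\le\tfrac14-n^{-\frac13+\varepsilon}\Big]
=O_{X,\varepsilon}\Big(\frac1n\Big).
\]
\end{thm}

Applying this to a genus two surface with $\lambda_1>\frac14$ \cite{Jen} gives
the following.

\begin{cor}
For every $\varepsilon>0$ and every sufficiently large $G$, there is a closed
connected hyperbolic surface of genus $G$ with
$\lambda_1\ge\frac14-G^{-1/3+\varepsilon}$.
\end{cor}

\begin{rem}
The exponent $\frac13$ arises as follows. To locate an eigenvalue to within
$1/q$ we use geodesics of length about $q$, and we control their statistics when
$n$ is larger than $q^3$. Conjecture \ref{conj} remains open.
\end{rem}

The same methods give the probability of an eigenvalue at a fixed distance from
$\frac14$. For a finitely generated $J\le\Gamma$, let $\chi(J)$ and
$\lambda_0(J)$ be the Euler characteristic and the bottom of the $L^2$-spectrum
of $J\backslash\HH$. Put
\[
\beta_k=\inf\{\lambda_0(J):\chi(J)\ge-k\},\qquad\text{so that}\qquad
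\tfrac14=\beta_0\ge\beta_1\ge\dots\ge\beta_{2g-2}=0 .
\]

\begin{thm}\label{thm:stair}
If $1\le k\le 2g-2$ and $\beta_k<\lambda<\beta_{k-1}$, then
$\Pb_n[\lnew\le\lambda]\asymp n^{-k}$ as $n\to\infty$.
\end{thm}

Theorem \ref{thm:main} is deduced in \S\ref{sec:main} from two results about
local statistics of $X_\phi$. A \emph{labeled graph} is a finite directed graph
with edges labeled by the $a_i$, in which each vertex has at most one incoming
and one outgoing edge with each label. Let $\emb_Y(\phi)$ be the number of
embeddings of a labeled graph $Y$ in the Schreier graph of $\phi$. A
\emph{statistic of complexity at most $q$} is a real linear combination
\[
F=\sum_Yc_Y\,\emb_Y,\qquad\sum_Y|c_Y|\le q^q,
\]
over labeled graphs with at most $q$ vertices. It is defined for all $n$ at once.
Put $\zeta_n=|\Hom(\Gamma,S_n)|/(n!)^{2g-1}$. Then $\zeta_n\ge1$ and
$\zeta_n\to2$; see \S\ref{sec:rep}.

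\begin{thm}\label{thm:expansion}
Fix integers $p\ge0$, $K\ge1$ and a real $\delta>0$. Let $F$ be a statistic of
complexity at most $q$, and let $M\ge1$ satisfy $|\E_m[F]|\le Mm^p$ for all
$m\ge1$. Then there are numbers $\nu_k$, with $|\nu_k|\ll Mq^{(3+\delta)k}$,
such that for all $n\ge1$
\[
\Big|\frac{\zeta_n\E_n[F]}{n^p}-\sum_{k=0}^{K-1}\frac{\nu_k}{n^k}\Big|
\ll M\Big(\frac{q^{3+\delta}}n\Big)^K .
\]
The implied constants depend only on $g,p,K,\delta$. In particular, if
$\E_n[F]=O_F(n^{p-K})$ as $n\to\infty$, then
\begin{equation}\label{eq:uniform}
|\E_n[F]|\ll Mq^{4K}n^{p-K}\qquad\text{for all }n\ge1 .
\end{equation}
\end{thm}

\begin{thm}\label{thm:weight}
For every $K\ge1$ there is a statistic $\Theta\ge0$ with $\E_n[\Theta]=O(1)$ and
$\Pb_n[\Theta\ne1]=O(1/n)$, such that for every fixed $\lambda<\frac14$
\[
\E_n\big[\Theta\cdot\mathbf 1\{\lnew\le\lambda\}\big]=O_\lambda(n^{-K}).
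\]
\end{thm}

It is essential here that $\Theta$ does not depend on $\lambda$.

\subsection{Related works}

\paragraph*{Other models.}
Hide and Magee \cite{HM} obtained the gap $\frac14-\varepsilon$ for random covers
of cusped surfaces, and with it the first closed surfaces with
$\lambda_1\to\frac14$. For Weil--Petersson random surfaces the gap
$\frac14-\varepsilon$ is due to Anantharaman and Monk \cite{AM}, and a polynomial
rate with an unspecified exponent to Hide, Macera and Thomas \cite{HMT2}.
Discarding rare dense regions, or \emph{tangles}, by inclusion--exclusion goes
back to Friedman \cite{Fri} and is also used in \cite{AM}. Our $\Theta$ is a
weight of this kind.

\paragraph*{The polynomial method.}
This method is due to Chen, Garza-Vargas, Tropp and van Handel \cite{CGTvH}.
Theorem \ref{thm:stair} is a surface analog of their staircase theorem
\cite[Thm.~3.6]{CGTvH}. Our Lemma \ref{lem:interp} is a variant of the
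interpolation inequality of \cite{CGvH}. That paper also uses, for the classical
ensembles, the fact that every coefficient of the $1/n$ expansion is supported on
the limiting spectrum. For random covers this fails because of tangles. Applying
the method to polynomials in a fixed function of the Laplacian follows
\cite{HMT2} and Kim and Tao \cite{KT}. The latter bound second moments of linear
statistics of $X_\phi$, and we need all moments.

\paragraph*{Statistics of random covers.}
Asymptotic expansions in this model were found by Magee and Puder \cite{MP}. An
effective version appears in \cite[Thm.~1.7]{MPvH}, in the range $n\ge Cq^C$ with
$C=C(g)$ unspecified. We follow the plan of that proof, which truncates a
character sum and shows that what remains is rational in $n$, but we need the
range $n\ge Cq^{1+\delta}$. Proposition \ref{prop:convex} is close to the
estimates for $\varepsilon$-adapted surfaces in \cite[\S5]{MNP}, and its first
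step is related to work of Cassidy \cite{Cas}.

\subsection{Structure of the proofs}

By Theorem \ref{thm:expansion}, a smooth eigenvalue count at scale $\eta$ has an
expansion whose remainder gains a factor of about $\eta^{-3}/n$ with each term.
To reach $\eta=n^{-1/3+\varepsilon}$, many terms must vanish. Theorem
\ref{thm:weight} makes them vanish once the weight $\Theta$ is inserted.

The main new argument is the proof of Theorem \ref{thm:weight}, which computes
none of these terms. In \cite{MNP} the trace formula is used at length $4\log n$,
so that one small eigenvalue can outweigh the identity term, of size about $n$.
We show that the spectrum near and above $\frac14$ cancels the identity term up
to an error whose moments are all small. One small eigenvalue is then visible at
length $c\log n$, for arbitrarily small $c>0$, as an excess of closed geodesics.
At such lengths the isolated geodesics satisfy a Poisson upper tail bound, so
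they cannot supply this excess. The other geodesics lie in a few subgroups of
bounded rank, and these grow too slowly unless $X_\phi$ has a tangle of bounded
size.

The geometric and algebraic tools are in \S\ref{sec:tiled} and \S\ref{sec:rep}.
Theorem \ref{thm:expansion} is proved in \S\ref{sec:prob}, and Theorems
\ref{thm:weight} and \ref{thm:stair} in \S\ref{sec:final}.

\subsection{Notation}

Both $A\ll B$ and $A=O(B)$ mean $|A|\le CB$, and $A\asymp B$ means
$A\ll B\ll A$. Constants may depend on $X$ and on parameters declared fixed, but
never on $n$ or $\phi$. We write $(n)_j=n(n-1)\cdots(n-j+1)$, and $\|\cdot\|_p$
for the norm of $L^p(\Pb_n)$. In \S\ref{sec:rep} and \S\ref{sec:prob} the letter
$\lambda$ denotes a partition.

\section{The proof of Theorem \ref{thm:main} given Theorems
\ref{thm:expansion} and \ref{thm:weight}}\label{sec:main}

\subsection{The trace formula and linear statistics}

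Let $\mathcal L$ be the set of oriented closed geodesics of $X$, identified with
the nontrivial conjugacy classes of $\Gamma$. For $\gamma\in\mathcal L$ let
$\ell(\gamma)$ be its length, $\ell_0(\gamma)$ the length of the underlying
primitive geodesic, and $\fix_\gamma$ the number of fixed points of
$\phi(\gamma)$. There are $O(e^T)$ geodesics of length at most $T$, and $\gamma$
is represented by a word of length $O(\ell(\gamma))$ \cite[\S2.1]{MNP}.

Let $\xi\in C_c^\infty(\R)$ be even and $\widehat\xi(r)=\int\xi(x)e^{-irx}dx$.
Subtracting Selberg's trace formula \cite[Thm.~9.5.3]{Bus} for $X$ from that for
$X_\phi$ gives
\begin{equation}\label{eq:trace}
\sum_{\frac14+r^2\text{ new}}\widehat\xi(r)
-(n-1)(g-1)\int_\R\widehat\xi(r)\,r\tanh(\pi r)\,dr
=\sum_{\gamma\in\mathcal L}
\frac{\ell_0(\gamma)\,\xi(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)}(\fix_\gamma-1).
\end{equation}
Here each new eigenvalue is counted with its multiplicity. We used that, for
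primitive $\gamma_0$, the closed geodesics over $\gamma_0^j$ correspond to the
cycles of $\phi(\gamma_0)$ of length $d\mid j$, and have primitive length
$d\,\ell(\gamma_0)$.

As in \cite[\S2.2]{MNP}, fix an even function $\psi\ge0$ in $C_c^\infty(-1,1)$
with $\widehat\psi\ge0$ on $\R$. Normalize it by $\int\psi=1$, and define
$H(\frac14+r^2)=\widehat\psi(r)$. Then $H$ maps $[0,\infty)$ into $I=[0,H(0)]$
and $[\frac14,\infty)$ into $[0,1]$. Since
$\widehat\psi(it)=\int\psi(x)\cosh(tx)dx$, the function $H$ is strictly
decreasing on $[0,\frac14]$, with $H(\frac14)=1$ and, for some $c_0>0$,
\begin{equation}\label{eq:H}
H(\tfrac14-\eta)\ge1+c_0\eta\qquad(0\le\eta\le\tfrac14).
\end{equation}
For continuous $u\colon I\to\R$ define
\[
S(u)=\sum_{\lambda\text{ new}}H(\lambda)u(H(\lambda))
-(n-1)(g-1)\int_\R\widehat\psi(r)\,u(\widehat\psi(r))\,r\tanh(\pi r)\,dr .
\]
If $u$ vanishes on $[0,1]$, the integral vanishes and only the eigenvalues below
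$\frac14$ contribute.

\begin{lem}\label{lem:S}
We have $|S(u)|\ll n\sup_I|u|$. Moreover, fix a statistic $\Theta$ and an integer
$p\ge1$. If $u$ is a polynomial of degree less than $q$ with $\sup_I|u|\le1$,
then $\Theta S(u)^p$ is a statistic of complexity $O(q)$.
\end{lem}

\begin{proof}
The first claim holds because $H\ge0$ and \eqref{eq:trace} with $\xi=\psi$ gives
$\sum_{\lambda\text{ new}}H(\lambda)\ll n$.

For the second, consider the number of all morphisms from a directed edge-labeled
graph with $v$ vertices to the Schreier graph. Sorting morphisms by the induced
partition of the vertices shows that this number has complexity at most $v$.
Conversely, by M\"obius inversion, $\Theta$ is a fixed linear combination of such
morphism counts. Products of morphism counts are morphism counts, and
$\fix_\gamma$ is one with $v\ll\ell(\gamma)$.

Write $yu(y)=\sum_{j=1}^qu_jy^j$, so that $\sum|u_j|\le e^{O(q)}$. Then $S(u)$ is
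the left side of \eqref{eq:trace} for $\xi=\sum u_j\psi^{*j}$, which is supported
in $[-q,q]$ and bounded by $e^{O(q)}$. So $\Theta S(u)^p$ is a combination of
morphism counts with $v\ll q$, whose coefficients have absolute sum $e^{O(q)}$.
\end{proof}

Let $T_j$ be the Chebyshev polynomials of the interval $I$, so $\sup_I|T_j|=1$.
The usual bound for Fourier coefficients shows that a smooth $u$ has an expansion
\begin{equation}\label{eq:cheb}
u=\sum_{j\ge0}\hat u_jT_j,\qquad|\hat u_j|\ll_s(1+j)^{-s}\|u\|_{C^s(I)} .
\end{equation}

\begin{prop}\label{prop:smooth}
Fix $K\ge1$ and a statistic $\Theta\ge0$ with $\E_n[\Theta]=O(1)$. For every
smooth $u$ there are numbers $\nu_k(u)$ such that, uniformly in $u$ and $n$,
\[
\Big|\zeta_n\E_n[\Theta S(u)]-\sum_{k=0}^K\nu_k(u)\,n^{1-k}\Big|
\ll n^{-K}\|u\|_{C^{3K+6}(I)} .
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:S}, $F=\Theta S(T_j)$ has complexity $O(1+j)$ and
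$|\E_m[F]|\ll m$. Apply Theorem \ref{thm:expansion} with $p=1$, with $K+1$ in
place of $K$, and with $\delta=1/(K+1)$. This gives the expansion for $u=T_j$,
with coefficients $O((1+j)^{3K+1})$ and error $O(n^{-K}(1+j)^{3K+4})$. Now sum
over $j$ using \eqref{eq:cheb}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We may assume $\varepsilon<\frac13$ and $n$ large. Fix an integer
$K\ge1/\varepsilon$, and take $\Theta$ from Theorem \ref{thm:weight} with $K+1$
in place of $K$.

Let $u$ be a smooth function vanishing on a neighborhood of $[0,1]$. There is
$\lambda<\frac14$ such that $|S(u)|\ll_u n\cdot\mathbf 1\{\lnew\le\lambda\}$.
Hence $\E_n[\Theta S(u)]=O_u(n^{-K})$. Letting $n\to\infty$ in Proposition
\ref{prop:smooth} shows that $\nu_0(u)=\dots=\nu_K(u)=0$. The same proposition
now gives
\begin{equation}\label{eq:vanish}
|\E_n[\Theta S(u)]|\ll n^{-K}\|u\|_{C^{3K+6}(I)}
\end{equation}
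for all such $u$, with a constant independent of $u$.

Put $\eta=n^{-1/3+\varepsilon}$. Choose $u\ge0$ that vanishes for
$y\le1+c_0\eta/2$, equals $1$ for $y\ge1+c_0\eta$, and has
$\|u\|_{C^{3K+6}}\ll\eta^{-3K-6}$. By \eqref{eq:H}, $S(u)\ge1$ whenever
$\lnew\le\frac14-\eta$, and $S(u)\ge0$ always. So \eqref{eq:vanish} gives
\[
\Pb_n[\lnew\le\tfrac14-\eta]\le\Pb_n[\Theta\ne1]+\E_n[\Theta S(u)]
\ll n^{-1}+n^{2-\varepsilon(3K+6)}\ll n^{-1}.
\]
This proves Theorem \ref{thm:main}. \qed

\section{Tiled surfaces and short loops}\label{sec:tiled}

\subsection{Convex tiled surfaces}

Glue a regular hyperbolic $4g$-gon with angles $2\pi/4g$ according to $R$, and
transport the resulting cell structure to $X$ by a fixed diffeomorphism. It has
one vertex $o$, edges $a_1,\dots,a_{2g}$ and one face. Every cover inherits a
cell structure, and the $1$-skeleton of $X_\phi$ is the Schreier graph. Around
each vertex, $4g$ half-edges alternate with $4g$ corners of faces. The
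\emph{type} of a half-edge or corner is its image in $X$.

Following \cite[\S3.1]{MNP}, a \emph{tiled surface} is a subcomplex of a possibly
disconnected cover of $X$, and morphisms are cellular maps over $X$. For compact
$Y$ let $\vv,\ee_i,\ff$ be the numbers of vertices, $a_i$-edges and faces.
Embeddings of $Y$ in $X_\phi$ are the same as embeddings of its $1$-skeleton, and
we write $\emb_Y$ for their number.

A \emph{gap} of $Y$ is a run of corners at a vertex, none of them in a face of
$Y$, leading from one half-edge of $Y$ to the next. We call $Y$ \emph{convex} if
it is a finite union of closed faces and every gap has at least $2g$ corners.
Disjoint unions of convex tiled surfaces are convex. The next lemma uses Scott's
convexification \cite{Sco}.

\begin{lem}\label{lem:convex}
There is $r_0=r_0(X)$ with the following property.
\begin{enumerate}
\item[(i)] For each primitive $\gamma$, the cylinder
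$\langle\gamma\rangle\backslash\HH$ contains a convex tiled annulus $A_\gamma$
that carries its fundamental group and lies within distance $r_0$ of its closed
geodesic. In particular $\vv(A_\gamma)\ll\ell(\gamma)$.
\item[(ii)] If $J\le\Gamma$ is nontrivial and finitely generated, each compact
subset of $J\backslash\HH$ lies in the interior of a convex tiled subsurface whose
inclusion is a homotopy equivalence.
\end{enumerate}
\end{lem}

\begin{proof}
Give the universal cover the metric in which the faces are regular. The edges
then join up into complete geodesics, which we call walls. For a closed convex
set $\cC$ with nonempty interior, let $\cC^+$ be the intersection of the closed
half-planes that contain $\cC$ and are bounded by walls. This is a geodesically
convex union of faces. So its gaps have angle at least $\pi$, that is, at least
$2g$ corners.

Every complete geodesic crosses a wall transversally. By cocompactness there are
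$\ell_1,\vartheta>0$ such that every segment of length $\ell_1$ crosses a wall,
at an interior point, at an angle at least $\vartheta$. Suppose $z$ is far from
$\cC$, and apply this to the last part of the shortest segment from $\cC$ to $z$.
The angle of parallelism tends to zero with distance, so the wall misses the
supporting line of $\cC$ perpendicular to that segment. It therefore separates
$z$ from $\cC$. Thus $\cC^+$ lies within a distance of $\cC$ that depends only on
$g$.

For (i), let $\cC$ be the $1$-neighborhood of the axis of $\gamma$ and take
$\langle\gamma\rangle\backslash\cC^+$. By the Morse lemma, the axes for the two
metrics lie at a uniformly bounded distance. For (ii), let $\cC$ be a large
neighborhood of the convex hull of the limit set and take $J\backslash\cC^+$.
This is compact because $J$ has no parabolic elements.
\end{proof}

\subsection{Resolutions and hulls}\label{sec:hulls}

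The following is the only result about random covers that we quote.

\begin{prop}[\cite{MNP,MP}]\label{prop:resolution}
Let $Y$ be a tiled surface that is a finite union of closed faces. There is a
finite family of morphisms $f\colon Y\to W_f$ to compact tiled surfaces such
that:
\begin{enumerate}
\item[(a)] every morphism $Y\to X_\phi$ factors in exactly one way as some $f$
followed by an embedding $W_f\to X_\phi$;
\item[(b)] every component of $W_f$ meets $f(Y)$, and $\vv(W_f)\ll_g\vv(Y)^2$;
\item[(c)] $\E_n[\emb_{W_f}]=O_{W_f}(n^{\chi(W_f)})$ as $n\to\infty$.
\end{enumerate}
\end{prop}

The family is the resolution of \cite[Thm.~3.24]{MNP}. Its members are obtained
by adding adjacent faces to the image of $Y$, and the number added is bounded in
\cite[Lem.~3.19]{MNP}. They are boundary reduced, and (c) is the bound of Magee
and Puder for boundary reduced surfaces \cite[\S1.6]{MP}; see also
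\cite[Thm.~5.1, Prop.~5.11]{MNP}.

For $\rho\ge1$, let $B_\rho\subset\HH$ be the union of the closed faces meeting
the ball of radius $\rho$ about a lift of $o$. Let $Y$ consist of $m$ disjoint
copies of $B_\rho$. Morphisms $Y\to X_\phi$ correspond to tuples
$\mathbf x\in[n]^m$ of vertices. The \emph{hull} $W_\rho(\mathbf x)\subset X_\phi$
is the image of the surface $W_f$ given by (a). It contains the $\rho$-balls
about the $x_i$, and each of its components contains some $x_i$.

For a connected subcomplex $W\subset X_\phi$, let $J_W\le\Gamma$ be the image of
$\pi_1(W)$. Then $W$ lifts to $J_W\backslash\HH$, and
\begin{equation}\label{eq:chi}
\chi(J_W)\ge\chi(W).
\end{equation}
Indeed, equality holds if $W$ is a closed surface. Otherwise $\pi_1(W)$ is free
of rank $1-\chi(W)$, and $\chi(J)\ge1-\mathrm{rank}(J)$ for every finitely
generated $J\le\Gamma$.

\subsection{Counting loops}

For a point $z$ in a cover $Z$ of $X$, let $\cN(z,\ell)$ be the number of
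elements of $\pi_1(Z,z)$ represented by loops of length at most $\ell$. Call $z$
\emph{$\rho$-tangled} if two non-commuting elements are represented by loops of
length at most $\rho$. We use repeatedly that the systole of $Z$ is at least that
of $X$.

\begin{lem}\label{lem:loops}
Let $J\le\Gamma$ be finitely generated and $Z=J\backslash\HH$. The following hold
with implied constants depending only on $X$.
\begin{enumerate}
\item[(i)] If $\lambda_0(J)\ge s(1-s)$ with $\frac12\le s\le1$, then
$\cN(z,\ell)\ll(1+\ell)e^{s\ell}$ for all $z\in Z$ and $\ell\ge0$.
\item[(ii)] For each $k\ge1$ there is $\rho_k=\rho_k(X)$ such that, if
$\chi(J)\ge-k$ and $Z$ has no $\rho_k$-tangled point, then $\lambda_0(J)=\frac14$.
\item[(iii)] If $J$ is not cyclic, a family of closed geodesics in $Z$ at mutual
distances greater than $3$ has $O(|\chi(J)|)$ members.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The operator on $L^2(Z)$ with kernel
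$\sum_{j\in J}\mathbf 1\{d(w,jw')\le\ell+1\}$ is a function of the Laplacian. Its
value at $\frac14+r^2$ is the Selberg transform
\[
4\sqrt2\int_0^{\ell+1}\cos(ru)\sqrt{\cosh(\ell+1)-\cosh u}\,du .
\]
So its norm is $O((1+\ell)e^{s\ell})$. Its quadratic form, evaluated on the
indicator of an embedded ball about $z$ of fixed radius at most $\frac12$, is
$\gg\cN(z,\ell)$.

(ii) It suffices to show that the critical exponent of $J$ is at most $\frac12$
\cite{Sul}. This is clear for cyclic $J$. Otherwise let $\cC\subset\HH$ be the
convex hull of the limit set, so that $J\backslash\cC$ has area $2\pi|\chi(J)|$.
Suppose there is no $\rho$-tangled point, with $\rho\ge4$. The elements moving a
given point by at most $\rho$ lie in a cyclic group, so there are $O(\rho)$ of
them. Hence $\cC\cap B(z,\rho/2)$ has area $O(k\rho)$ for every $z$.

Let $z\in\cC$ and $\frac12\le r\le\rho/2$. Consider points of $\cC$ on the circle
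of radius $r$ about $z$, at mutual distances at least $\frac12$. The angles
$\vartheta$ at $z$ between consecutive points satisfy $\vartheta\gg e^{-r}$, and
all but at most three satisfy $\vartheta\le\pi/2$. Each of the latter gives a
triangle in $\cC\cap B(z,\rho/2)$ whose area $A$ satisfies
\[
\tan\frac A2=\frac{\tau^2\sin\vartheta}{1-\tau^2\cos\vartheta}
\gg\frac{\vartheta}{e^{-r}+\vartheta^2}\gg1,\qquad\tau=\tanh\frac r2 .
\]
These triangles have disjoint interiors, so there are $O(k\rho)$ points. Take a
maximal such set for each $r\in\frac12\mathbf Z$, and add $z$. This covers
$\cC\cap B(z,\rho/2)$ by at most $Ck\rho^2$ unit balls centered in $\cC$. By
convexity and induction, $\cC\cap B(z,1+j(\rho/2-1))$ is covered by
$(Ck\rho^2)^j$ such balls. Each contains $O(1)$ points of the orbit $Jz$. So the
critical exponent is at most $\log(Ck\rho^2)/(\rho/2-1)$, which is less than
$\frac12$ for large $\rho$.

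(iii) A lift of a closed geodesic is a side of an ideal triangle in $\cC$. The
inscribed disc of this triangle touches that side and has diameter
$\log3<\frac32$. The projections of these discs, one for each geodesic, are
disjoint subsets of $J\backslash\cC$, each of area $\gg1$.
\end{proof}

\section{Representations of symmetric groups}\label{sec:rep}

\subsection{Background}

For $\lambda\vdash N$ let $V^\lambda$, $\chi_\lambda$ and $d_\lambda$ be the
irreducible representation of $S_N$, its character and its dimension. For
$\mu\vdash b$ and $N\ge2b$ put $\mu[N]=(N-b,\mu)\vdash N$. We use the following
standard facts.
\begin{enumerate}
\item[(F1)] $\zeta_N=\sum_{\lambda\vdash N}d_\lambda^{2-2g}$, and
$\sum_{\lambda\vdash N}d_\lambda^{-s}\to2$ for every $s>0$
\cite[Prop.~3.2, Thm.~1.1]{LS}.
\item[(F2)] $\binom{N-b}b\le d_{\mu[N]}\le N^b$. If the first row and first
column of $\lambda$ are both shorter than $2N/3$, then $d_\lambda\ge c_1^N$ for
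an absolute $c_1>1$ \cite[Lem.~2.1, Prop.~2.4]{LS}.
\item[(F3)] $\chi_{\mu[N]}(\sigma)$ is a polynomial, independent of $N$, in the
numbers $\fix(\sigma^j)$. Its degree is at most $b$ when $\fix(\sigma^j)$ is
given weight $j$ \cite[I.7, Ex.~14]{Mac}. In particular $d_{\mu[N]}$ is a
polynomial in $N$.
\item[(F4)] Let $|\Omega|=N\ge2b$, and let $\Omega^{(b)}$ be the set of
$b$-tuples of distinct elements of $\Omega$. Let
$\cH(\Omega)\subset\ell^2(\Omega^{(b)})$ consist of the real functions whose sum
over any one coordinate, the others being held fixed, is zero. Then
$\cH(\Omega)\cong\bigoplus_{\mu\vdash b}V^{\mu[N]}\otimes V^\mu$ as a
representation of $\Sym(\Omega)\times S_b$ \cite[\S6.1]{SS}; see also
\cite[\S2.2]{Cas}.
\end{enumerate}

\subsection{Representations of large dimension}

Let $\Lambda(N,B)$ be the set of $\lambda\vdash N$ with at least $B$ boxes
outside the first row and at least $B$ boxes outside the first column.

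\begin{lem}\label{lem:tail}
For each $\delta>0$ there are $\kappa>0$ and $N_0$ such that
$\sum_{\lambda\in\Lambda(N,B)}d_\lambda^{-2}\le N^{-\kappa B}$ whenever $B\ge1$
and $N\ge\max(N_0,B^{1+\delta})$.
\end{lem}

\begin{proof}
Transposition preserves $d_\lambda$, so suppose the first row, of length $N-b$,
is at least as long as the first column. If $b>N/3$ then $d_\lambda\ge c_1^N$.
Otherwise $d_\lambda\ge(2N/3b)^b$. This expression is log-concave in
$b\in[B,N/3]$, so it is at least $\min\{(2N/3B)^B,2^{N/3}\}$. Since
$B\le N^{1/(1+\delta)}$, in all cases $d_\lambda\ge N^{2\kappa B}$ for some
$\kappa=\kappa(\delta)>0$ and large $N$. The sum is therefore at most
$N^{-2\kappa B}\sum_\lambda d_\lambda^{-1}$, and (F1) finishes the proof.
\end{proof}

\begin{lem}\label{lem:commutator}
Let $G\le S_N$ be the pointwise stabilizer of $v$ points, and let $k_i,l_i$ be
independent uniform elements of $G$. Let $\sigma$ be obtained from the word
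$[k_1,l_1]\cdots[k_g,l_g]$ by inserting fixed elements of $S_N$ at any positions.
Then $|d_\lambda\E[\chi_\lambda(\sigma)]|\le N^{5gv}d_\lambda^{-2}$ for all
$\lambda\vdash N$.
\end{lem}

\begin{proof}
Write $V^\lambda|_G=\bigoplus_\nu V^\nu\otimes M_\nu$. By Frobenius reciprocity,
each $\nu$ that occurs has $d_\nu\ge d:=d_\lambda N^{-v}$. Hence
$m:=\sum\dim M_\nu\le N^v$.

Let $A$ be an operator on $V^\lambda$. Schur orthogonality gives
$\E[kAk^{-1}]=\sum_Pd_\nu^{-1}\tr(P^*A)P$. Here $P$ runs over the at most $m^2$
operators $\mathrm{Id}_{V^\nu}\otimes(\text{matrix unit of }M_\nu)$. It also shows
that $\E[\tr(Al)\,l^{-1}]$ acts on $V^\nu\otimes M_\nu$ as
$d_\nu^{-1}A_\nu\otimes\mathrm{Id}$, where $A_\nu$ is the partial trace over
$M_\nu$ of the corresponding diagonal block of $A$. This operator has norm at
most $m\|A\|/d$. So for unitary $s_1,s_2,s_3$,
\[
\big\|\E[ks_1ls_2k^{-1}s_3l^{-1}]\big\|
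=\Big\|\sum_Pd_\nu^{-1}Ps_3\,\E\big[\tr(s_2P^*s_1l)\,l^{-1}\big]\Big\|
\le\frac{m^3}{d^2}\le\frac{N^{5v}}{d_\lambda^2}.
\]
Multiply the $g$ independent blocks and bound the trace by $d_\lambda$ times the
norm. This gives
$|d_\lambda\E[\chi_\lambda(\sigma)]|\le N^{5gv}d_\lambda^{2-2g}$.
\end{proof}

\subsection{Representations of small dimension}

In this subsection $b$ is fixed and $n\to\infty$. Let $\Omega$, $\Omega'$ and
$U\subset\Omega\cap\Omega'$ be sets of size $n-O(1)$. Let $\Pi,\Pi'$ be the
orthogonal projections onto $\cH(\Omega),\cH(\Omega')$.

A \emph{pattern} $\pi$ is a set of pairs
$(x,y)\in\Omega^{(b)}\times\Omega'^{(b)}$ specified as follows, for some
$j=j(\pi)$. We prescribe $j$ coordinates of $x$ and their values in
$\Omega\setminus U$, and $j$ coordinates of $y$ and their values in
$\Omega'\setminus U$. The remaining entries of $x$ and $y$ lie in $U$ and agree
according to a prescribed bijection of the coordinates. There are $O(1)$
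patterns. Put
\[
w_\pi=n^{-(b-j(\pi))/2}\,(\Pi\otimes\Pi')\mathbf 1_\pi .
\]

\begin{lem}\label{lem:harmonic}
\begin{enumerate}
\item[(i)] $\Pi(x,x')\ll n^{-|x\triangle x'|/2}$, where $x\triangle x'$ is the
symmetric difference of the two sets of entries.
\item[(ii)] The orthogonal projection onto the $\Sym(U)$-invariant vectors of
$\cH(\Omega)\otimes\cH(\Omega')$ has the form
$\sum_{\pi,\pi'}O(1)\,w_{\pi'}w_\pi^*$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) We induct on $|x'\setminus x|=|x\triangle x'|/2$, starting from
$|\Pi(x,x')|\le1$. Suppose $x'_t\notin x$. As $x'_t$ varies, the values of
$\Pi(x,\cdot)$ sum to zero. By equivariance, $n-O(1)$ of them equal $\Pi(x,x')$.
The other $O(1)$ have $|x'\setminus x|$ smaller by one.

(ii) The invariant vectors are spanned by the projections of the indicators of
the $\Sym(U)$-orbits of pairs $(x,y)$. Call an entry \emph{unmatched} if it lies
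in $U$ and occurs in only one of $x,y$. The orbits with no unmatched entry are the
patterns. If an orbit has an unmatched entry, let that entry vary freely. The
indicator of the resulting set is killed by $\Pi\otimes\Pi'$. This set is the
union of the given orbit and of orbits with fewer unmatched entries. By
induction, the $w_\pi$ span the invariant vectors.

The codimension of $\cH(\Omega)$ is $O(n^{b-1})$, so by transitivity
$\|(1-\Pi)\delta_x\|^2\ll1/n$, and likewise for $\Pi'$. Within a pattern, each of
$x,y$ determines the other. Hence
$\|(\Pi\otimes\Pi')\mathbf 1_\pi-\mathbf 1_\pi\|\ll n^{-1/2}\|\mathbf 1_\pi\|$.
Distinct patterns are disjoint and $|\pi|\sim n^{b-j(\pi)}$. So the Gram matrix
of the $w_\pi$ tends to the identity, and its inverse is bounded.
\end{proof}

\section{Estimates for the expected number of embeddings}\label{sec:prob}

\subsection{An interpolation lemma}

\begin{lem}\label{lem:interp}
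Let $D\ge1$ and $m_0\ge15D$ be integers. Let $\Phi(x)=P(x)/\prod_i(1-j_ix)$,
where $P$ is a polynomial of degree at most $D$, there are at most $D$ factors,
and $0\le j_i<m_0$. If $|\Phi(1/m)|\le1$ for all integers $m\ge m_0$, then
$|\Phi(x)|\le8e^4$ for all complex $x$ with $|x|\le1/(2D^2m_0)$.
\end{lem}

\begin{proof}
The even polynomial $Q(y)=P(y^2/m_0)(1-y^2)^D$ has degree at most $4D$. It
satisfies $|Q|\le1$ at the points $y_m=\sqrt{m_0/m}$, $m\ge m_0$. These decrease
from $1$ to $0$ in steps of at most $1/(2m_0)$. Let $\|Q\|=\sup_{[-1,1]}|Q|$.
Chebyshev's growth bound for polynomials gives
\[
\sup_{[0,1/m_0]}|P|\le6^D\sup_{[0,1/2m_0]}|P|\le12^D\|Q\| .
\]
So $|Q(y)|\le(12/13)^D\|Q\|$ when $12/13\le y^2\le1$, and $\|Q\|$ is attained on
$[0,\sqrt{12/13}]$. On that interval Bernstein's inequality gives
$|Q'|\le4\sqrt{13}D\|Q\|\le15D\|Q\|$. Hence $\|Q\|\le1+15D\|Q\|/(2m_0)$, and so
$\|Q\|\le2$.

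For complex $|y|\le1/D$, the Bernstein--Walsh inequality gives
$|Q(y)|\le2(|y|+\sqrt{1+|y|^2})^{4D}\le2e^4$. Put $y^2=m_0x$. To recover
$\Phi(x)$ we divide $Q(y)$ by at most $2D$ factors, each of modulus at least
$1-1/(2D^2)$. Their product has modulus at least $\frac14$.
\end{proof}

\subsection{A character sum and its truncation}

Let $Y$ be a compact tiled surface, or a labeled graph, in which case $\ff=0$.
Identify its vertices with a set $V\subset[n]$. Let
$\alpha=(\alpha_i)\in S_n^{2g}$ be uniform among the tuples whose Schreier graph
contains the edges of $Y$. Let $R(\alpha)$ be the permutation obtained by
following the word $R$ in that graph.

For a corner type $c$, let $\Omega_c\subset[n]$ be the set of points at which the
corner of type $c$ does not belong to a face of $Y$. It has $N=n-\ff$ elements. A
side of the $4g$-gon with label $a_i^{\pm1}$, going from corner $c$ to corner
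$c'$, gives a bijection $\alpha_i^{\pm1}\colon\Omega_c\to\Omega_{c'}$. Let
$\sigma\in S_N$ be the composition of these $4g$ bijections. It is $R(\alpha)$
with $\ff$ fixed points removed, so it is even. Since
$N!\cdot\mathbf 1\{\sigma=1\}=\sum_\lambda d_\lambda\chi_\lambda(\sigma)$,
\begin{equation}\label{eq:formula}
\zeta_n\E_n[\emb_Y]=\frac{(n)_\vv(n)_\ff}{\prod_i(n)_{\ee_i}}
\sum_{\lambda\vdash N}d_\lambda\E[\chi_\lambda(\sigma)] .
\end{equation}

\begin{lem}\label{lem:truncate}
\begin{enumerate}
\item[(i)] For $\mu\vdash b$ and $n\ge\vv+2b$, $\E[\chi_{\mu[N]}(\sigma)]$ is a
polynomial in $n$ divided by $\prod_i(n-\ee_i)_{2b}$.
\item[(ii)] For all $\delta,A>0$ there are integers $C,C'$, depending only on
$g,\delta,A$, such that for integers $q\ge\max(1,\vv)$ and $n\ge C'q^{1+\delta}$,
\[
\Big|\sum_{\lambda\vdash N}d_\lambda\E[\chi_\lambda(\sigma)]
-2\sum_{|\mu|<Cq}d_{\mu[N]}\E[\chi_{\mu[N]}(\sigma)]\Big|\le n^{-Aq}.
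\]
\end{enumerate}
\end{lem}

\begin{proof}
(i) We have $\fix(\sigma^j)=\fix(R(\alpha)^j)-\ff$. By (F3) it suffices to treat
a monomial of weight at most $b$ in the numbers $\fix(R(\alpha)^j)$. It counts
tuples of closed walks that together use each label at most $2b$ times. Sort
these by the isomorphism type, relative to $Y$, of the union of $Y$ with the
marked walks. A type with $v'$ new vertices and $e_i'\le2b$ new $a_i$-edges
contributes $(n-\vv)_{v'}/\prod_i(n-\ee_i)_{e_i'}$.

(ii) Condition on the restrictions of the $\alpha_i$ to $V$. Then
$\alpha_i=\alpha_i^0k_i$, with $\alpha_i^0$ fixed and the $k_i$ independent and
uniform in $\Sym([n]\setminus V)$. Identify the sets $\Omega_c$ with one another
by bijections fixing $[n]\setminus V$. Then $\sigma$ has the form required in
Lemma \ref{lem:commutator}, so
$|d_\lambda\E[\chi_\lambda(\sigma)]|\le n^{5gq}d_\lambda^{-2}$. By Lemma
\ref{lem:tail}, $\Lambda(N,Cq)$ contributes at most
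$n^{5gq}N^{-\kappa Cq}\le n^{-Aq}$, if first $C$ and then $C'$ is taken large.
The remaining partitions are the $\mu[N]$ with $|\mu|<Cq$ and their transposes.
These two disjoint families contribute equally because $\sigma$ is even.
\end{proof}

\subsection{Proof of Theorem \ref{thm:expansion}}

Apply \eqref{eq:formula} and Lemma \ref{lem:truncate}, with $A=K+2$, to each
graph in $F$. The prefactor in \eqref{eq:formula} is at most $n^q$, and
$\sum|c_Y|\le q^q\le n^q$. Put $q'=(2C+1)q$. Each denominator
$\prod_i(n)_{\ee_i+2b}$ divides $((n)_{q'})^{2g}$. So there is a polynomial $P$
such that the function $\Phi(x)=x^pP(1/x)/((1/x)_{q'})^{2g}$ satisfies
\begin{equation}\label{eq:Phi}
\big|n^{-p}\zeta_n\E_n[F]-\Phi(1/n)\big|\le n^{-K}\qquad(n\ge C'q^{1+\delta}).
\end{equation}
In particular $\Phi(1/n)\ll M$ for these $n$.

Now $\Phi$ is a Laurent polynomial of top degree at most $D=2gq'+p$, divided by
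$\prod_{0\le j<q'}(1-jx)^{2g}$. It is bounded along a sequence tending to $0$, so
the numerator is a polynomial. Lemma \ref{lem:interp}, with
$m_0\asymp q^{1+\delta}$, shows that $\Phi$ is holomorphic and $O(M)$ on the disc
of radius $r=1/(2D^2m_0)\asymp q^{-3-\delta}$.

Let $\nu_k$ be the Taylor coefficients of $\Phi$ at $0$. Cauchy's estimate gives
$\nu_k\ll Mr^{-k}$. For $n\ge2/r$ the theorem follows from \eqref{eq:Phi} by
summing the tail of the Taylor series. For $n<2/r$, each of the terms
$n^{-p}\zeta_n\E_n[F]$ and $\nu_kn^{-k}$ is itself $O(M(rn)^{-K})$. Finally, if
$\E_n[F]=O_F(n^{p-K})$ then $\nu_0=\dots=\nu_{K-1}=0$, and taking $\delta=1$ gives
\eqref{eq:uniform}. \qed

\subsection{A uniform estimate for convex tiled surfaces}

The next estimate allows the number of components of $Y$ to grow with $n$.

\begin{prop}\label{prop:convex}
As $n\to\infty$, $\E_n[\emb_Y]=(1+o(1))\,n^{\chi(Y)}$, uniformly over convex
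tiled surfaces $Y$ with $1\le\vv\le n^{1/10}$.
\end{prop}

\begin{proof}
\emph{Step 1. For fixed convex $Y$ and fixed $\mu\vdash b$, $b\ge1$, we show}
\begin{equation}\label{eq:order}
\E[\chi_{\mu[N]}(\sigma)]=O_{Y,\mu}\big(n^{(1-2g)b}\big).
\end{equation}
By (F4) it suffices to bound the expected trace of $\tau\sigma$ on $\cH$, for
each $\tau\in S_b$.

Number the half-edge types $h\in\mathbf Z/4g\mathbf Z$ in cyclic order, and let
$c_h$ be the corner between $h$ and $h+1$. Let $U_h\subset[n]$ be the set of
points at which $h$ does not belong to an edge of $Y$. Then
$U_h\subset\Omega_{c_{h-1}}\cap\Omega_{c_h}$, and these three sets define the
\emph{patterns at $h$}.

Let $h,h'$ be the outgoing and incoming half-edges of $a_i$. The two sides of the
polygon labeled $a_i^{\pm1}$ lead from the two corners at $h$ to the two corners
at $h'$. So $\alpha_i$ defines an isometry between the corresponding tensor
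products of two spaces $\cH(\Omega_c)$. Write $\alpha_i=\alpha_i^0k$ with $k$
uniform in $\Sym(U_h)$. The fixed permutation $\alpha_i^0$ takes patterns at $h$
to patterns at $h'$. By Lemma \ref{lem:harmonic}(ii), the expectation of the
isometry is $\sum O(1)\,w_{\pi'}w_\pi^*$, over patterns $\pi$ at $h$ and $\pi'$
at $h'$.

The inverse of a real isometry is its transpose. So the expected trace is the
contraction of these $2g$ tensors over the $4g$ corners, with $\tau$ inserted at
one corner. By Lemma \ref{lem:harmonic}(i), it is bounded by a constant times a
sum, over choices of a pattern $\pi_h$ at each $h$, of
\begin{equation}\label{eq:network}
n^{-2gb+\frac12\sum_hj(\pi_h)}\sum_{(x_h,y_h)\in\pi_h\ \forall h}\ \prod_h
n^{-|y_h\triangle x_{h+1}|/2}.
\end{equation}

Fix a term of this sum and a point $z\in[n]$ occurring in it. Consider the
occurrences of $z$ in the cyclic sequence $x_1,y_1,\dots,x_{4g},y_{4g}$. Link an
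occurrence in $x_h$ to one in $y_h$ if $z\in U_h$. Link occurrences in $y_h$ and
$x_{h+1}$ whenever both exist, and call such a link a \emph{passage}. The
occurrences now form either one closed loop or a union of arcs. Each end of an
arc is either a \emph{break}, where $z\in y_h\triangle x_{h+1}$, or a \emph{pin},
where $z$ is a prescribed entry of $\pi_h$. In total there are
$2\sum_hj(\pi_h)$ pins.

The terms of \eqref{eq:network} fall into $O(1)$ orbits under
$\Sym([n]\setminus V)$. An orbit contributes at most
$n^{-2gb+\sum_z\omega(z)}$, where the sum is over the points occurring in one of
its terms and
\[
\omega(z)=\mathbf 1\{z\notin V\}+\tfrac14\#\{\text{pins of }z\}
-\tfrac12\#\{\text{breaks of }z\}.
\]
We claim that $\omega(z)\le\frac1{4g}\#\{\text{passages of }z\}$. If $z\notin V$
there are no pins. Then either there is a closed loop, with $4g$ passages, or
there are at least two breaks. If $z\in V$, only an arc with two pins makes a
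positive contribution, namely $\frac12$. Such an arc runs through a whole gap of
$Y$ at $z$, so it has at least $2g$ passages by convexity. This proves the claim.
There are at most $4gb$ passages altogether, so $\sum_z\omega(z)\le b$, and
\eqref{eq:order} follows.

\emph{Step 2. Uniformity.} Use Lemma \ref{lem:truncate}(ii) with $q=\vv$ and
$\delta=A=1$. Let $\mu\vdash b$ with $1\le b<C\vv$. By (F2), the quantity
$n^{-b}\E[\chi_{\mu[N]}(\sigma)]$ is bounded by $1$. By Lemma
\ref{lem:truncate}(i), it is a rational function of $x=1/n$ to which Lemma
\ref{lem:interp} applies, with $D=(4g+1)b$ and $m_0\ll\vv$. So it is bounded by
$8e^4$ on a disc of radius $\gg\vv^{-3}$. By \eqref{eq:order} it vanishes at $0$
to order at least $2gb\ge4b$. The Schwarz lemma gives, with $C_1=C_1(g)$,
\[
\big|d_{\mu[N]}\E[\chi_{\mu[N]}(\sigma)]\big|
\le8e^4n^{2b}\Big(\frac{C_1\vv^3}n\Big)^{4b}
=8e^4\Big(\frac{C_1^4\vv^{12}}{n^2}\Big)^b .
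\]
There are at most $2^b$ partitions of $b$, and the empty partition contributes
$1$. So the sum in \eqref{eq:formula} is $2+o(1)$. The prefactor is
$n^{\chi(Y)}(1+O(\vv^2/n))$, and $\zeta_n\to2$.
\end{proof}

\section{Proofs of Theorems \ref{thm:weight} and \ref{thm:stair}}
\label{sec:final}

\subsection{Setup: hulls and moments}

\begin{lem}\label{lem:hull}
For $m\ge1$ and $k\ge0$ there is $C$ such that for all $\rho\ge1$ and $n\ge1$,
\[
\E_n\big[\#\{\mathbf x\in[n]^m:\chi(W_\rho(\mathbf x))\le-k\}\big]
\le Ce^{C\rho}n^{-k}.
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:resolution}(a), the count equals $F=\sum\emb_{W_f}$,
summed over the $f$ with $\chi(W_f)\le-k$. By (b), each $W_f$ has at most
$v=e^{O(\rho)}$ vertices. Up to isomorphism, there are $v^{O(v)}$ tiled surfaces
of this size with $m$ marked vertices. So $F$ has complexity $e^{O(\rho)}$. Also
$0\le F\le n^m$, and $\E_n[F]=O_\rho(n^{-k})$ by (c). Apply \eqref{eq:uniform}
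with $p=m$ and $K=m+k$.
\end{proof}

\begin{lem}\label{lem:moments}
Fix an even $p\ge2$. Then $\|\fix_\gamma\|_p\ll\ell(\gamma)^4$ for all
$\gamma\in\mathcal L$, and $\|S(u)\|_p\ll\|u\|_{C^6(I)}$ for all smooth $u$.
\end{lem}

\begin{proof}
Fix nontrivial $\gamma_1,\dots,\gamma_m$, and then a large $\rho$. If each $x_i$
is fixed by $\phi(\gamma_i)$, every component of $W_\rho(\mathbf x)$ contains an
essential loop, so $\chi(W_\rho(\mathbf x))\le0$. By Lemma \ref{lem:hull},
$\E_n[\prod_i\fix_{\gamma_i}]$ is bounded as $n\to\infty$. Hence so are
$\E_n[\fix_\gamma^p]$ and, by \eqref{eq:trace}, $\E_n[S(T_j)^p]$, for fixed
$\gamma$ and $j$. Now \eqref{eq:uniform} with $K=p$, together with Lemma
\ref{lem:S}, gives $\|\fix_\gamma\|_p\ll\ell(\gamma)^4$ and
$\|S(T_j)\|_p\ll(1+j)^4$. Conclude by \eqref{eq:cheb} and Minkowski's inequality.
\end{proof}

Call a closed geodesic of $X_\phi$ \emph{$\rho$-crowded} if it has length at most
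$\rho$ and passes within distance $\rho$ of a $\rho$-tangled point.

\begin{lem}\label{lem:crowded}
For each $k\ge1$ there are $m,C$ such that, for all $\rho\ge1$, the probability
that $X_\phi$ has $m$ $\rho$-crowded geodesics at mutual distances greater than
$3$ is at most $Ce^{C\rho}n^{-k}$.
\end{lem}

\begin{proof}
Put $\rho'=2\rho+\diam X$. For the $i$th geodesic, choose a vertex $x_i$ whose
$\rho'$-ball contains the geodesic and the two loops at the nearby tangled point.
Every component $W$ of $W_{\rho'}(\mathbf x)$ then has $J_W$ non-cyclic. Lift $W$
to $J_W\backslash\HH$. By Lemma \ref{lem:loops}(iii) and \eqref{eq:chi}, $W$
contains $O(-\chi(W))$ of the geodesics. So $-\chi(W_{\rho'}(\mathbf x))\gg m$.
Take $m$ large in terms of $k$ and apply Lemma \ref{lem:hull}.
\end{proof}

\subsection{A small eigenvalue forces many short loops}

\begin{prop}\label{prop:key}
Fix $\frac12\le s<1$, $0\le\lambda<s(1-s)$ and $K\ge1$. Fix any sufficiently
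small $c>0$ and put $L=\lfloor c\log n\rfloor$. The probability that
$\lnew\le\lambda$ and
\begin{equation}\label{eq:few}
\cN(z,\ell)\le L^2e^{s\ell}\qquad\text{for all }z\in X_\phi,\ 0\le\ell\le2L
\end{equation}
is $O(n^{-K})$.
\end{prop}

\begin{proof}
Call an event \emph{rare} if it has probability $O(n^{-K})$. Put
$\theta_0=H(s(1-s))\ge1$, and choose $\theta_0<\theta_1<\theta_2<H(\lambda)$.
Since $L\asymp\log n$, Markov's inequality with a large $p$ shows that
\begin{equation}\label{eq:rare}
\text{if }\|Z\|_p\ll_pL^6\theta_1^L\text{ for all even }p,
\text{ then the event }|Z|>\theta_2^L\text{ is rare.}
\end{equation}
We estimate $S(y^{L-1})$ in two ways.

\emph{The spectral side.} Fix a smooth $\omega\colon I\to[0,1]$ that equals $1$
on $[0,1]$ and vanishes for $y\ge\theta_1$. Then
$\|\omega y^{L-1}\|_{C^6}\ll L^6\theta_1^L$, so Lemma \ref{lem:moments} and
\eqref{eq:rare} apply to $S(\omega y^{L-1})$. The remainder
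$S((1-\omega)y^{L-1})$ is a sum of non-negative terms over the new eigenvalues.
So outside a rare event,
\begin{equation}\label{eq:lower}
\lnew\le\lambda\quad\Longrightarrow\quad S(y^{L-1})\ge H(\lambda)^L-\theta_2^L .
\end{equation}

\emph{The geometric side.} By \eqref{eq:trace},
\[
S(y^{L-1})=\sum_{\ell(\gamma)\le L}c_\gamma(\fix_\gamma-1),\qquad
c_\gamma=\frac{\ell_0(\gamma)\,\psi^{*L}(\ell(\gamma))}{2\sinh(\ell(\gamma)/2)}
\ge0 .
\]
For $0\le t\le\frac12$, the function $e^{tx}\psi^{*L}(x)$ is the $L$th
convolution power of $e^{tx}\psi(x)$, so it is $O(\widehat\psi(it)^L)$. Taking
$t=0$ and $t=s-\frac12$ gives
\begin{equation}\label{eq:c}
c_\gamma\ll\ell_0(\gamma)e^{-\ell(\gamma)/2},\qquad
c_\gamma\ll L\,\theta_0^Le^{-s\ell(\gamma)}.
\end{equation}
For primitive $\gamma$, the fixed points of $\phi(\gamma)$ correspond to the
closed lifts of $\gamma$ of degree one, and also to the morphisms
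$A_\gamma\to X_\phi$. Put $\rho=L+4r_0$, and let $I_\gamma$ be the number of
these lifts that are not $\rho$-crowded. Let $\mathcal P$ contain one of the two
orientations of each primitive geodesic of length at most $L$. Then
$S(y^{L-1})\le Z_1+Z_2+Z_3$, where
\[
Z_1=\sum_{\gamma\text{ not primitive}}c_\gamma\fix_\gamma,\qquad
Z_2=\sum_{\gamma\in\mathcal P}2c_\gamma(\fix_\gamma-I_\gamma),\qquad
Z_3=\sum_{\gamma\in\mathcal P}2c_\gamma(I_\gamma-1).
\]

\emph{Proper powers.} By \eqref{eq:c}, the coefficients in $Z_1$ have sum
$\ll\sum_{\gamma\in\mathcal P}\ell(\gamma)e^{-\ell(\gamma)}\ll L^2$. Lemma
\ref{lem:moments} gives $\|Z_1\|_p\ll_pL^6$. So $Z_1>\theta_2^L$ is rare.

\emph{Crowded lifts.} Apply Lemma \ref{lem:crowded} with $k=K+1$, and take $c$
small enough that $e^{C\rho}\ll n$. Outside a rare event, a maximal family of
$\rho$-crowded geodesics at mutual distances greater than $3$ has $O(1)$ members.
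There are then $O(L)$ points such that every $\rho$-crowded geodesic passes within
distance $4$ of one of them. Distinct closed geodesics of length at most $\ell$
passing within distance $4$ of $z$ give distinct elements counted by
$\cN(z,\ell+8)$. So if \eqref{eq:few} holds, there are $O(L^3e^{s\ell})$ crowded
lifts of length at most $\ell$, for each $\ell\le L$. Summing the second bound in
\eqref{eq:c} over unit intervals of length gives $Z_2\ll L^5\theta_0^L$. Thus
$Z_2\le\theta_2^L$ for large $n$.

\emph{Uncrowded lifts.} We claim that the annuli $A_\gamma\to X_\phi$ of the
uncrowded lifts, for $\gamma\in\mathcal P$, are embedded and pairwise disjoint.
Suppose not. Since the $\gamma$ are primitive, there are then two distinct lines
in the universal cover, at distance at most $2r_0$, each covering an uncrowded
lift. The corresponding deck transformations do not commute, and both move some
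point of the first line by at most $L+4r_0$. So an uncrowded lift contains a
$\rho$-tangled point, which is a contradiction.

It follows that $\prod_{\gamma\in\mathcal P}(I_\gamma)_{m_\gamma}\le\emb_Y$,
where $Y$ is the disjoint union of $m_\gamma$ copies of each $A_\gamma$. This $Y$
is convex, with $\chi(Y)=0$ and $\vv(Y)\ll L\sum m_\gamma$. For large $n$,
Proposition \ref{prop:convex} gives
\[
\E_n\Big[\prod_{\gamma\in\mathcal P}(I_\gamma)_{m_\gamma}\Big]\le2
\qquad\text{whenever }\sum m_\gamma\le n^{1/20}.
\]
Let $\mathcal E$ be the event $\sum I_\gamma\le n^{1/20}$. By Lemma
\ref{lem:moments}, $\|\sum I_\gamma\|_p\ll_pe^LL^4$, so the complement of
$\mathcal E$ is rare if $c<1/40$. Expand
\[
\prod_\gamma e^{2c_\gamma I_\gamma}=\sum_{(m_\gamma)}\prod_\gamma
\frac{(e^{2c_\gamma}-1)^{m_\gamma}}{m_\gamma!}\,(I_\gamma)_{m_\gamma}.
\]
All terms are non-negative, and on $\mathcal E$ those with
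$\sum m_\gamma>n^{1/20}$ vanish. By \eqref{eq:c}, $c_\gamma\ll1$ and
$\sum_{\mathcal P}c_\gamma^2\ll L^3$. Therefore
\[
\E_n\big[\mathbf 1_{\mathcal E}\,e^{Z_3}\big]
\le2\exp\Big(\sum_{\gamma\in\mathcal P}\big(e^{2c_\gamma}-1-2c_\gamma\big)\Big)
\le e^{O(L^3)}.
\]
Since $\theta_2^L$ grows like a positive power of $n$, the event $Z_3>\theta_2^L$
is rare.

Outside a rare event, \eqref{eq:few} therefore implies
$S(y^{L-1})\le3\theta_2^L$. For large $n$ we have $H(\lambda)^L>4\theta_2^L$, so
\eqref{eq:lower} excludes $\lnew\le\lambda$.
\end{proof}

\begin{cor}\label{cor:key}
Fix $\frac12\le s<1$, $0\le\lambda<s(1-s)$ and $k\ge1$. Let $\mathcal G$ be the
event that $\lambda_0(J)\ge s(1-s)$ for every finitely generated subgroup $J$,
with $\chi(J)>-k$, of the fundamental group of a component of $X_\phi$. Then
$\Pb_n[\mathcal G\text{ and }\lnew\le\lambda]\ll n^{-k+1/4}$.
\end{cor}

\begin{proof}
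Apply Lemma \ref{lem:hull} with $m=1$ and $\rho=2L+\diam X$, where
$L=\lfloor c\log n\rfloor$ and $c$ is small. Except with probability
$O(n^{-k+1/4})$, every hull $W=W_\rho(x)$ has $\chi(J_W)\ge\chi(W)>-k$. All loops
of length at most $2L$ at a given point lie in one such hull, so they lift to
loops in $J_W\backslash\HH$. On $\mathcal G$, Lemma \ref{lem:loops}(i) then gives
\eqref{eq:few} for large $n$. Apply Proposition \ref{prop:key} with $K=k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:weight}}

Let $\rho=\rho_{K+1}+2\,\diam X$, with $\rho_{K+1}$ from Lemma
\ref{lem:loops}(ii). Consider the finitely many pairs of non-commuting elements
of $\pi_1(X,o)$ represented by loops of length at most $\rho$. Let $\cT$ be the
sum, over these pairs, of the number of their common fixed points. It is a sum of
morphism counts, so every polynomial in $\cT$ is a statistic. It lies between the
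number of $\rho$-tangled vertices and a constant multiple of that number. It has
four further properties.

\begin{enumerate}
\item Each moment of $\cT$ is bounded in $n$, by Lemma \ref{lem:moments}.

\item $\Pb_n[\cT>0]\ll1/n$. Indeed, a $\rho$-tangled vertex $x$ has
$\chi(W_\rho(x))\le-1$, and Lemma \ref{lem:hull} applies.

\item There is an even integer $r\ge2$ with $\Pb_n[\cT>r]\ll n^{-2K}$. To see
this, take $m$ from Lemma \ref{lem:crowded} with $k=2K$. By the lower bound on
the systole, there is a constant $\rho'\ge\rho$ such that each $\rho$-tangled
vertex is within distance $\rho'$ of a closed geodesic of length at most $\rho$.
That geodesic is $\rho'$-crowded. A ball of fixed radius contains $O(1)$
vertices. So if $\cT$ exceeds a large constant, there are $m$ $\rho$-tangled
vertices at mutual distances greater than $4\rho'+3$. Their geodesics are at
mutual distances greater than $3$, and Lemma \ref{lem:crowded} applies.

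\item $\Pb_n[\cT=0\text{ and }\lnew\le\lambda]\ll_\lambda n^{-K}$ for every
$\lambda<\frac14$. Indeed, if $\cT=0$ then no point of $X_\phi$, or of a cover of
$X_\phi$, is $\rho_{K+1}$-tangled. By Lemma \ref{lem:loops}(ii), the event
$\mathcal G$ of Corollary \ref{cor:key} then holds with $s=\frac12$ and $k=K+1$.
\end{enumerate}

Define
\[
\Theta=\prod_{j=1}^r\Big(1-\frac{\cT}j\Big).
\]
Then $\Theta=1$ if $\cT=0$, $\Theta=0$ if $1\le\cT\le r$, and
$0<\Theta\le\cT^r$ if $\cT>r$. Properties 1 and 2 give $\E_n[\Theta]\ll1$ and
$\Pb_n[\Theta\ne1]\ll1/n$. Properties 1, 3 and 4 and the Cauchy--Schwarz
inequality give
\[
\E_n\big[\Theta\cdot\mathbf 1\{\lnew\le\lambda\}\big]
\le\Pb_n[\cT=0,\ \lnew\le\lambda]+\|\cT^r\|_2\,\Pb_n[\cT>r]^{1/2}
\ll_\lambda n^{-K}.
\]
This proves Theorem \ref{thm:weight}, and so completes the proof of Theorem
\ref{thm:main}. \qed

\subsection{Proof of Theorem \ref{thm:stair}}

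\emph{Upper bound.} Write $\beta_{k-1}=s(1-s)$ with $\frac12\le s<1$, and choose
$\lambda<\lambda'<\beta_{k-1}$. The event $\mathcal G$ of Corollary \ref{cor:key}
always holds, so $\Pb_n[\lnew\le\lambda']\ll n^{-k+1/4}$. Take a smooth $u\ge0$
that vanishes for $y\le H(\lambda')$ and equals $1$ for $y\ge H(\lambda)$. Then
$S(u)\ge0$, and $S(u)=0$ unless $\lnew\le\lambda'$. H\"older's inequality and
Lemma \ref{lem:moments}, with $p$ large, give $\E_n[S(u)]\ll n^{-k+1/2}$. So all
the coefficients in Proposition \ref{prop:smooth}, applied with $\Theta=1$ and
$K=k$, vanish. Hence $\Pb_n[\lnew\le\lambda]\le\E_n[S(u)]\ll n^{-k}$.

\emph{Lower bound.} Choose $J$ with $\chi(J)\ge-k$ and $\lambda_0(J)<\lambda$.
Then $\chi(J)=-k$, because $\lambda<\beta_{k-1}$. Choose
$\xi\in C_c^\infty(J\backslash\HH)$ with Rayleigh quotient less than $\lambda$.
By Lemma \ref{lem:convex}(ii), $\xi$ is supported in the interior of a convex
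tiled surface $Y$ with fundamental group $J$.

If $Y$ embeds in $X_\phi$, extend $\xi$ by zero to $X_\phi$. Almost every fiber
of $X_\phi\to X$ meets $Y$ in $\ff(Y)$ points. So the projection of $\xi$ onto
the functions lifted from $X$ has squared norm at most $\ff(Y)\|\xi\|^2/n$.
Removing this projection does not increase the Dirichlet energy. Hence, for large
$n$, $\emb_Y>0$ implies $\lnew\le\lambda$.

By Proposition \ref{prop:convex}, $\E_n[\emb_Y]\sim n^{-k}$. A pair of embeddings
of $Y$ is determined by the images $\mathbf x\in[n]^2$ of a base vertex. For a
large fixed $\rho$, each component of $W_\rho(\mathbf x)$ contains a copy of $Y$
in its interior. Thicken such a component to a subsurface and cut it along the
boundary of this copy. No piece is a disc, because the boundary curves of $Y$ are
essential. So each component has Euler characteristic at most $\chi(Y)=-k$. Lemma
\ref{lem:hull} now gives $\E_n[\emb_Y^2]\ll n^{-k}$, and therefore
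\[
\Pb_n[\emb_Y>0]\ge\frac{\E_n[\emb_Y]^2}{\E_n[\emb_Y^2]}\gg n^{-k}.
\]
This proves Theorem \ref{thm:stair}. \qed

\end{document}
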